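\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{{\cal M}}
\newcommand{\F}{{\cal F}}
\newcommand{\D}{{\cal D}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eop}{\hfill$\Box$\medskip}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{col}[theo]{Corollary}

\begin{document}
\title{Anti-self-dual four-manifolds with a real twistor volume form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Closed anti-self-dual four-manifolds of signature $(++--)$ whose real twistor space carries a volume form are studied. In the space-time oriented case they are shown to be symplectic, and to be Zollfrei exactly when they are diffeomorphic to $S^2\times S^2$. It follows that all null geodesics of every scalar-flat indefinite K\"ahler metric on $S^2\times S^2$ are closed, so that every such metric arises from the holomorphic disc construction of LeBrun and Mason. No symmetry, smallness or deformation hypothesis is needed. It is also proved that the Zollfrei property is closed among all anti-self-dual metrics on $S^2\times S^2$, and therefore survives arbitrarily large deformations.
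\end{abstract}

\section{Introduction}
In signature $(++--)$ the anti-self-dual (ASD) equations are ultrahyperbolic, and their solutions on a closed four-manifold can depend on arbitrary functions. The global twistor theory of these solutions rests on a dynamical condition, named by Guillemin \cite{Gu}.
\begin{defi}
A pseudo-Riemannian metric is Zollfrei if the image of each maximal null geodesic is an embedded circle.
\end{defi}
The basic example is the difference $g_0$ of the two unit round metrics on $S^2\times S^2$. It is conformally flat, K\"ahler and scalar-flat. Tod \cite{To} and Kamada \cite{Ka} found an infinite-dimensional family of scalar-flat K\"ahler deformations of $g_0$ with a circle symmetry. These are Zollfrei, and Nakata \cite{Na} described their twistor spaces explicitly. See \cite{DGM} for a survey of four-dimensional geometry in this signature.

The closest earlier work is that of LeBrun and Mason \cite{LM}. They proved that the Zollfrei property is open among ASD metrics. They also proved that a space-time oriented Zollfrei ASD manifold is homeomorphic to $S^2\times S^2$, and parametrises a family of holomorphic discs in $\CP^3$. Their results are sharper in the K\"ahler case, but there too the starting point is a metric known to be Zollfrei. Two questions about the reach of this construction have, to our knowledge, remained open.
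\begin{itemize}
\item Is every scalar-flat indefinite K\"ahler metric on $\CP^1\times\CP^1$ Zollfrei? A deformation argument does not decide this, because the space of such metrics is not known to be connected.
\item Can the Zollfrei property be lost along a large deformation through general ASD metrics?
\end{itemize}
We shall show that the answer to the first is yes, and to the second no.

Our approach to the first question has an analogue in the twistor description of parallel spinors. Dunajski \cite{Du} encoded a parallel real spinor $\iota^{A'}$ in the real section $\iota^{A'}\pi_{A'}$ of $\kappa^{-1/4}$, where $\kappa$ is the canonical bundle of the twistor space. In the same way a K\"ahler form gives the section $\omega^{A'B'}\pi_{A'}\pi_{B'}$ of $\kappa^{-1/2}$, found by Pontecorvo \cite{Po} in Riemannian signature. This quadratic has no real roots, so its inverse square is a volume form on the space of real $\alpha$-surfaces. For Zollfrei metrics this form appears in \cite{LM}. We use it before knowing that the space of $\alpha$-surfaces is a manifold. It is then an invariant transverse measure for a foliation, and the Gauss--Bonnet theorem of Connes can detect a spherical leaf.

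In the next section $\alpha$-surfaces are treated as pseudo-holomorphic curves. In Section \ref{Svol} twistor volume forms are defined, constructed for scalar-flat K\"ahler metrics, and turned into symplectic forms. Section \ref{Szoll} characterises Zollfrei metrics (Theorem \ref{main}), determines the underlying manifold up to diffeomorphism, and answers the first question (Corollary \ref{kahler}). The second question is answered in Section \ref{Sdef}, where an area bound is obtained by counting intersections. A compactness lemma for leaves is placed in the Appendix.

\section{Real $\alpha$-surfaces as pseudo-holomorphic curves}
Throughout, $\M$ is a closed, connected, oriented four-manifold with a $C^\infty$ metric $g$ of signature $(++--)$. Choose an orthogonal splitting $T\M=T_+\oplus T_-$ into a positive and a negative plane bundle. We assume that $g$ is {\em space-time oriented}: the bundles $T_\pm$ are oriented, and together they give the orientation of $\M$. This can always be arranged if $\M$ is simply connected.

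Let $(e^1,e^2)$ and $(e^3,e^4)$ be local oriented orthonormal coframes of $T_+$ and $T_-$. Put
\[
\zeta=e^1+ie^2,\qquad \eta=e^3+ie^4,\qquad \omega=e^1\wedge e^2+e^3\wedge e^4,
\]
so that $g=|\zeta|^2-|\eta|^2$. The forms $\zeta,\eta$ are of type $(1,0)$ for a global almost complex structure $J$, which induces the given orientation. We write $c_1=c_1(T\M,J)$.

The $\alpha$-planes at a point are the null planes
\[
\Pi_\lambda=\{\eta=\lambda\zeta\},\qquad \lambda=e^{i\psi}.
\]
They are complex lines for $J$, and we orient them accordingly. The plane $\Pi_\lambda$ is the kernel of the self-dual two-form
\begin{equation}\label{Sigma}
\Sigma_\lambda=\frac{i}{2}(\eta-\lambda\zeta)\wedge\overline{(\eta-\lambda\zeta)}
=\omega+\mathrm{Im}\,(\lambda\,\zeta\wedge\overline\eta).
\end{equation}

Let $p:\F\to\M$ be the circle bundle of $\alpha$-planes. The Levi-Civita connection defines horizontal subspaces on $\F$. Let $\theta$ be the one-form which annihilates them and restricts to $\d\psi$ on each fibre. The {\em twistor distribution} $\D$ assigns to $\Pi\in\F$ the horizontal lift of $\Pi$. Regarding (\ref{Sigma}) as a two-form $\Sigma$ on $\F$, we have
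\begin{equation}\label{kernel}
\D=\ker(\theta\wedge\Sigma).
\end{equation}
By Penrose's theorem \cite{Pe}, $\D$ is integrable if and only if $g$ is ASD. In that case $p$ immerses each leaf as a totally geodesic null surface, called an $\alpha$-surface. Every null geodesic lies in one of them. The {\em real twistor space} is the space of leaves. It need not be Hausdorff.

We shall use the following results. The authors of \cite{LM} take the opposite orientation, and speak of self-dual metrics and $\beta$-surfaces.
\begin{theo}[\cite{LM}]\label{LMth}
Let $g$ be ASD.
\begin{itemize}
\item[(a)] The connection induced on each $\alpha$-surface is projectively flat.
\item[(b)] If $g$ is Zollfrei, then every leaf of $\D$ is a two-sphere which $p$ embeds in $\M$.
\item[(c)] If $g$ is Zollfrei, then $\M$ parametrises a family of holomorphic discs in $\CP^3$ with boundaries on a totally real copy of $\RP^3$. The $\alpha$-surfaces are the subfamilies passing through a given point of this $\RP^3$.
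\item[(d)] If $g$ is Zollfrei, then so is every ASD metric sufficiently $C^2$-close to $g$.
\end{itemize}
\end{theo}

\begin{lemma}\label{basic}
Let $g$ be ASD.
\begin{itemize}
\item[(a)] The leaves through two distinct points of $p^{-1}(x)$ project to surfaces meeting transversally and positively at $x$.
\item[(b)] The Euler class of $\D$ satisfies $2e(\D)=p^*c_1$.
\item[(c)] Let $L$ be a spherical leaf, let $C=p_*[L]$, and let $\delta$ be the number of unordered pairs of distinct points of $L$ with the same image in $\M$. Then
\[
c_1\cdot C=4,\qquad C^2=2+2\delta.
\]
\item[(d)] If every leaf is a sphere with $C^2=2$, then $g$ is Zollfrei.
\end{itemize}
\end{lemma}
{\bf Proof:} Two distinct $\alpha$-planes are distinct complex lines in $(T_x\M,J)$, which gives (a). The projections of $\Pi_\lambda$ to $T_+$ and $T_-$ are complex linear isomorphisms. Hence $p^*T\M\cong\D\oplus\D$ as complex bundles, which gives (b). For a spherical leaf it follows that $c_1\cdot C=4$ and that the normal bundle of the immersion $p|_L$ has degree two. By (a), each of the $\delta$ pairs adds two to the self-intersection. This proves (c).

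In (d) each $\alpha$-surface is an embedded sphere, by (c). Its flat projective structure has a developing map to the round $S^2$. This is a local diffeomorphism between spheres, hence a diffeomorphism, and it takes geodesics to great circles. \eop

\section{Volume forms on the real twistor space}\label{Svol}
The following definition makes sense however badly the leaves behave.
\begin{defi}
A twistor volume form for $g$ is a smooth closed three-form $\nu$ on $\F$ whose kernel at every point is $\D$.
\end{defi}
Such a form defines a holonomy-invariant transverse measure. By (\ref{kernel}), after changing the sign of $\nu$ if necessary,
\begin{equation}\label{nu}
\nu=f\,\theta\wedge\Sigma,\qquad f>0.
\end{equation}
We always make this choice of sign.

An indefinite K\"ahler surface will be oriented by the square of its K\"ahler form. This is opposite to the complex orientation.
\begin{prop}\label{Kvol}
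A scalar-flat K\"ahler metric of signature $(++--)$ is space-time oriented and ASD, and admits a twistor volume form.
\end{prop}
{\bf Proof:} Let $I$ be the parallel complex structure. Choose $T_\pm$ to be $I$-invariant, and orient $T_+$ by $I$ and $T_-$ by $-I$. The K\"ahler form is then $\omega$, and $\zeta,\overline\eta$ are of type $(1,0)$ for $I$. The map
\[
\Pi_\lambda\longmapsto\Upsilon=\lambda\,\zeta\wedge\overline\eta
\]
identifies $\F$ with the circle bundle of the canonical line bundle of $I$. The inverse map is $\Upsilon\mapsto\ker(\omega+\mathrm{Im}\,\Upsilon)$. Since $\omega$ is parallel, the identification respects parallel transport. Thus $\theta$ is the connection form of the canonical bundle, and $\d\theta$ is, up to sign, the pull-back of the Ricci form.

The connection is torsion-free, so the tautological form $\Upsilon$ satisfies $\d\Upsilon=i\theta\wedge\Upsilon$. Hence $\theta\wedge\d\Upsilon=0$. The Ricci form has type $(1,1)$, so $\d\theta\wedge\Upsilon=0$. Using also $\d\omega=0$, we obtain
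\[
\d\big(\theta\wedge(\omega+\mathrm{Im}\,\Upsilon)\big)=\d\theta\wedge\omega .
\]
The right-hand side is a constant multiple of the scalar curvature times $\omega\wedge\omega$, and so vanishes. Therefore $\nu=\theta\wedge\Sigma$ is closed. In particular its kernel $\D$ is integrable, and $g$ is ASD. \eop

The next result recovers a substitute for the K\"ahler form from an arbitrary twistor volume form.
\begin{prop}\label{sympl}
Let $\nu$ be a twistor volume form, and let $\Omega=p_*\nu$ be its integral over the fibres of $p$. Then $\Omega$ is a self-dual symplectic form compatible with $J$. In particular it is positive on every $\alpha$-plane. Moreover
\begin{equation}\label{average}
\int_\F e(\D)\wedge\nu=\frac12\,c_1\cdot[\Omega],
\end{equation}
where $\F$ is oriented by $p^*\omega\wedge\nu$.
\end{prop}
{\bf Proof:} Integration over closed fibres takes closed forms to closed forms. By (\ref{nu}),
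\[
\Omega_x=\int_0^{2\pi}f(x,e^{i\psi})\,\Sigma_{e^{i\psi}}\,\d\psi .
\]
Formula (\ref{Sigma}) shows that each $\Sigma_\lambda$ has type $(1,1)$ for $J$, and that
\[
\Sigma_\lambda(v,Jv)=|\eta(v)-\lambda\zeta(v)|^2 .
\]
For $v\neq0$ this vanishes for at most one $\lambda$. Hence $\Omega$ is a positive $(1,1)$-form, and it is self-dual because each $\Sigma_\lambda$ is. Finally,
\[
\int_\F p^*\beta\wedge\nu=\int_\M\beta\wedge\Omega
\]
for every two-form $\beta$ on $\M$. The sign is checked by taking $\beta=\omega$, when both sides are positive. Lemma \ref{basic}(b) now gives (\ref{average}). \eop

\section{Closed null geodesics}\label{Szoll}
The left-hand side of (\ref{average}) is the average Euler characteristic of the leaves. Its sign is significant because of the following theorem.
\begin{theo}[\cite{Co}; see also \cite{Gh}]\label{connes}
Let $\D$ be an oriented two-dimensional foliation of a closed manifold, with a holonomy-invariant transverse measure. If $e(\D)$ is positive on the associated foliation cycle, then the leaves diffeomorphic to $S^2$ form a set of positive measure.
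\end{theo}
The sign of the right-hand side is governed by two results of symplectic topology, which rest on the work of Gromov, McDuff and Taubes.
\begin{theo}\label{ruled}
\mbox{}
\begin{itemize}
\item[(a)] {\em\cite{LL,LaM}} Every symplectic form $\Omega$ on $S^2\times S^2$ is diffeomorphic to a sum of area forms on the factors. In particular $c_1\cdot[\Omega]>0$.
\item[(b)] {\em\cite{Li,OO}} A closed symplectic four-manifold with $c_1\cdot[\Omega]>0$ is obtained from $\CP^2$, or from an $S^2$-bundle over a closed oriented surface, by a finite number (possibly zero) of blow-ups. In particular $b^+=1$.
\end{itemize}
\end{theo}
We can now state the main result.
\begin{theo}\label{main}
Let $(\M,g)$ be a closed, connected, space-time oriented ASD four-manifold of signature $(++--)$. If $g$ is Zollfrei, then it admits a twistor volume form. Conversely, if $g$ admits a twistor volume form $\nu$ and $\Omega=p_*\nu$, then the following are equivalent:
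\begin{itemize}
\item[(i)] $g$ is Zollfrei;
\item[(ii)] $\M$ is diffeomorphic to $S^2\times S^2$;
\item[(iii)] $c_1\cdot[\Omega]>0$;
\item[(iv)] at least one leaf of $\D$ is a sphere.
\end{itemize}
\end{theo}
{\bf Proof:} Whenever all leaves are spheres, Reeb stability shows that they are the fibres of a smooth bundle
\begin{equation}\label{fibration}
S^2\longrightarrow\F\longrightarrow P
\end{equation}
over a closed three-manifold. The base is orientable because $\F$ and $\D$ are. By Theorem \ref{LMth}(b) this applies to a Zollfrei metric, and the pull-back of any volume form on $P$ is then a twistor volume form.

\smallskip
\noindent{\bf Converse.} Theorem \ref{LMth}(b) gives (i)$\Rightarrow$(iv). By Proposition \ref{sympl}, $c_1$ is the first Chern class of the symplectic manifold $(\M,\Omega)$. So Theorem \ref{ruled}(a) gives (ii)$\Rightarrow$(iii). Formula (\ref{average}) and Theorem \ref{connes} give (iii)$\Rightarrow$(iv). It remains to deduce (i) and (ii) from (iv).

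{\em Step 1: all leaves are spheres.} Let $U\subset\F$ be the union of the spherical leaves. It is non-empty by assumption, and open by Reeb stability. Let $U_0$ be a connected component of $U$. It is a union of leaves. Their homology class is locally constant, so they all have the same value of $\int_Lp^*\Omega$.

Fix a Riemannian metric on $\F$. The form $p^*\Omega$ is positive on $\D$, and $\F$ is compact. Hence the Riemannian area form of $\D$ is bounded by a constant multiple of $p^*\Omega|_\D$, and the leaves in $U_0$ have uniformly bounded area. By Lemma \ref{limit}, applied with $\D_n=\D$, the closure of $U_0$ lies in $U$. So $U_0$ is closed as well as open, and $U_0=\F$.

We therefore have the fibration (\ref{fibration}), and $\nu$ descends to a volume form on $P$. Let $C\in H_2(\M,\mathbb Z)$ be the common class of the $\alpha$-surfaces. By Lemma \ref{basic}(c),
\begin{equation}\label{class}
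c_1\cdot C=4,\qquad C^2\geq2.
\end{equation}

{\em Step 2: $\M$ is simply connected, with $b^+=1$ and $b_2\leq2$.} Formula (\ref{average}) now reads $c_1\cdot[\Omega]=4\int_P\nu>0$, so Theorem \ref{ruled}(b) applies and $b^+=1$.

Suppose that $\M$ comes from an $S^2$-bundle over a surface of positive genus, and let $B$ be the class of a fibre. Then $B\neq0$ in real homology, and $B^2=0$. A map from a sphere to the base has degree zero, so $B\cdot C=0$. This is impossible, since $b^+=1$ and $C^2>0$ force $C^\perp$ to be negative definite. Thus $\M$ is simply connected.

The Gysin sequence of the circle bundle $\F\to\M$ now gives
\[
b_2(\F)=b_2(\M)-1+b_1(\F).
\]
Here $b_1(\F)$ is $1$ if the Euler class of this bundle vanishes, and $0$ otherwise. The Gysin sequence of (\ref{fibration}) and Poincar\'e duality on $P$ give
\[
b_2(\F)\leq b_2(P)+1=b_1(P)+1=b_1(\F)+1.
\]
Hence $b_2(\M)\leq2$.

{\em Step 3: the $\alpha$-surfaces are embedded.} By Step 2,
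\[
c_1^2=2\chi(\M)+3\tau(\M)=10-b_2(\M)\geq8 .
\]
Since $b^+=1$, the reversed Cauchy--Schwarz inequality and (\ref{class}) yield
\[
16=(c_1\cdot C)^2\geq c_1^2\,C^2\geq8\cdot2 .
\]
Equality holds throughout. In particular $C^2=2$, and $g$ is Zollfrei by Lemma \ref{basic}(d).

Equality also shows that $b_2(\M)=2$ and that $c_1$ is Poincar\'e dual to $2C$. As $H^2(\M,\mathbb Z)$ has no torsion, $\M$ is spin. The only simply connected manifolds with $b_2=2$ in Theorem \ref{ruled}(b) are $S^2\times S^2$ and $\CP^2\#\overline{\CP^2}$. The second is not spin, which proves (ii). \eop

Proposition \ref{Kvol} and Theorems \ref{main} and \ref{LMth}(c) together answer the first question of the Introduction.
\begin{col}\label{kahler}
A closed, connected, scalar-flat K\"ahler surface of signature $(++--)$ is Zollfrei if and only if it is diffeomorphic to $S^2\times S^2$. In particular, every scalar-flat indefinite K\"ahler metric on $\CP^1\times\CP^1$ is Zollfrei, and its conformal structure arises from a family of holomorphic discs in $\CP^3$ with boundaries on a totally real $\RP^3$.
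\end{col}
The next statement follows from Theorem \ref{main} and Proposition \ref{sympl}. For its last part, rescale $g$ so that $\Omega$ has the same length as $\omega$.
\begin{col}
A closed, connected, space-time oriented Zollfrei ASD four-manifold is diffeomorphic to $S^2\times S^2$. Its conformal class contains an indefinite almost-K\"ahler metric.
\end{col}

\subsection{Examples}
Let $(X,h)$ be a closed oriented surface of constant curvature, and let $g$ be the difference of the two pull-backs of $h$ to $X\times X$. This metric is scalar-flat and K\"ahler. For the volume form of Proposition \ref{Kvol} we have $\Omega=2\pi\omega$ and
\[
c_1\cdot[\Omega]=4\pi\,\chi(X)\,\mathrm{Area}(X).
\]
The $\alpha$-surfaces are locally the graphs of orientation-preserving local isometries of $X$.

\smallskip
\noindent{\bf (1)} For $X=S^2$ the real twistor space is $SO(3)=\RP^3$, and $\nu$ is a multiple of the Haar measure.

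\smallskip
\noindent{\bf (2)} For $X=T^2$ we have $c_1\cdot[\Omega]=0$, and almost every leaf is a plane. So the inequality in Theorem \ref{main}(iii) must be strict.

\smallskip
\noindent{\bf (3)} For $X$ of genus two, $c_1\cdot[\Omega]<0$ and no leaf is a sphere. The Euler characteristic and signature are nevertheless those of $S^2\times S^2$. So characteristic numbers alone cannot replace Theorem \ref{ruled}(a).

\section{Deformations of Zollfrei metrics}\label{Sdef}
A limit of Zollfrei metrics does not come with an evident twistor volume form, since the forms provided by Theorem \ref{main} might degenerate. We bound the areas of the leaves instead by using the $\alpha$-surfaces to measure one another.
\begin{theo}\label{closed}
Let $g_n$ be Zollfrei ASD metrics on $\M=S^2\times S^2$, converging in $C^2$ to a smooth metric $g$ of signature $(++--)$. Then $g$ is ASD and Zollfrei.
\end{theo}
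{\bf Proof:} The Weyl tensors converge, so $g$ is ASD. For large $n$ define $A_n=(g^{-1}g_n)^{-1/2}$ by its power series about the identity. These are isometries from $(T\M,g)$ to $(T\M,g_n)$, and they converge to the identity in $C^2$. We use them to identify the bundle of $\alpha$-planes of $g_n$ with the bundle $\F$ of $g$. The twistor distributions then become integrable plane fields $\D_n$ on $\F$ which converge to $\D$ in $C^1$.

Fix a Riemannian metric on $\F$. The second fundamental forms of the leaves of $\D_n$ are bounded independently of $n$, and so are their Gauss curvatures. By Bishop's inequality there is a constant $a$ bounding the area of every intrinsic unit ball in every leaf.

By Theorem \ref{LMth}(b), the $\alpha$-surfaces of $g_n$ are embedded spheres. They are homologous to one another, since they come from the fibres of (\ref{fibration}). Parts (a) and (c) of Lemma \ref{basic} show that
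\begin{equation}\label{two}
\mbox{distinct $\alpha$-surfaces of $g_n$ meet in exactly two points.}
\end{equation}

Let $z\in\F$, and choose $z'\neq z$ in the same fibre of $p$. Take small plaques of $\D$ through $z$ and $z'$, of intrinsic diameter less than $1/2$. Their projections meet transversally at $p(z)$. In fixed charts about $z$ and $z'$, the nearby plaques of $\D_n$ are graphs over fixed discs, obtained by solving ordinary differential equations along rays. They converge in $C^1$ to the two chosen plaques as $n\to\infty$ and as their base points tend to $z$ and $z'$ respectively.

Let $\Delta_n\subset\M$ be the projection of the plaque of $\D_n$ through $z'$. Transverse intersections persist, so $z$ has a neighbourhood $V$ with the following property. For all large $n$ and all $w\in V$, the plaque of $\D_n$ through $w$ has diameter less than one, and its projection meets $\Delta_n$ transversally at some point.

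Cover $\F$ by finitely many such neighbourhoods $V^1,\dots,V^N$, with corresponding discs $\Delta_n^1,\dots,\Delta_n^N$. Let $n$ be large, and let $L$ be a leaf of $\D_n$. Mark the points of $L$ at which $p(L)$ meets one of the discs transversally. Each disc lies in an $\alpha$-surface of $g_n$. If that surface is $p(L)$, the disc contributes no marked point, because $p(L)$ is embedded. Otherwise it contributes at most two, by (\ref{two}). So there are at most $2N$ marked points. Every point of $L$ lies within intrinsic distance one of a marked point, and therefore
\[
\mathrm{Area}(L)\leq2Na .
\]

Now let $z\in\F$ be arbitrary, and apply Lemma \ref{limit} to the leaves $L_n$ of $\D_n$ through $z$. The leaf of $\D$ through $z$ is a sphere, homologous up to sign to some $L_n$. Its image in $\M$ therefore has self-intersection two. By Lemma \ref{basic}(d), $g$ is Zollfrei. \eop

Combining this with the openness statement in Theorem \ref{LMth}(d) answers the second question.
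\begin{col}
In the space of smooth ASD metrics of signature $(++--)$ on $S^2\times S^2$, with the $C^2$ topology, the Zollfrei metrics form an open and closed subset. In particular, every metric in the connected component of a scalar-flat K\"ahler metric is Zollfrei.
\end{col}
{\bf Remarks:}
\begin{itemize}
\item We have not decided whether every ASD metric of signature $(++--)$ on $S^2\times S^2$ is Zollfrei. A counterexample could admit no twistor volume form, and could not be a $C^2$ limit or a deformation of metrics which admit one.
\item Bounding the volume of compact leaves by a closed form, as in Step 1, is a standard device in foliation theory \cite{EMS}. Compare also the use of the K\"ahler form in \cite{LM}. Averaging a family of positively intersecting surfaces to obtain a symplectic form, as in Proposition \ref{sympl}, is an idea of Gromov \cite{Gr}. The count in Theorem \ref{closed} is a discrete version of Crofton's formula.
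\end{itemize}

\section{Appendix--limits of spherical leaves}
We use the compactness theorem of Langer \cite{La}, in the form valid in any codimension due to Breuning \cite{Br}. Let $f_n:S^2\to\R^m$ be immersions whose images contain a fixed point, and whose areas and second fundamental forms are uniformly bounded. Then, after passing to a subsequence and composing with diffeomorphisms of $S^2$, the $f_n$ converge in $C^1$ to a $C^1$ immersion.
\begin{lemma}\label{limit}
Let $\D_n$ and $\D$ be smooth, oriented, integrable fields of two-planes on a closed Riemannian manifold $\F$, with $\D_n\to\D$ in $C^1$. Let $L_n$ be spherical leaves of $\D_n$ with uniformly bounded area, and let $z_n\in L_n$ converge to $z$. Then the leaf $L$ of $\D$ through $z$ is a sphere, and $[L]=\pm[L_n]$ for infinitely many $n$.
\end{lemma}
{\bf Proof:} Embed $\F$ in some $\R^m$. The induced metric is comparable to the given one, so the areas remain bounded. The second fundamental form of $L_n$ in $\R^m$ is controlled by the embedding and the $C^1$ norm of $\D_n$. Apply the compactness theorem to the translates $L_n+(z-z_n)$. A subsequence of the $L_n$, suitably parametrised, converges in $C^1$ to an immersion $f:S^2\to\F$ which passes through $z$ and is tangent to $\D$.

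In any foliation chart the transverse coordinates are locally constant along $f$. So $f$ is a local diffeomorphism into $L$ with its leaf topology. As $S^2$ is compact, $f$ is a covering of $L$. Since $L$ is oriented, it is a sphere and the covering has one sheet. Uniformly close maps into $\F$ are homotopic, which gives the statement about homology classes. \eop

\end{document}
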